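\documentclass[11pt]{amsart}
\usepackage{cite,hyperref}
\usepackage[text={6.1in,8.5in},centering]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Lg}{Lg}
\DeclareMathOperator{\sd}{sd}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}

\begin{document}
\title{A census of growth exponents of mapping class sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  For finite complexes $X$ and $Y$ with $Y$ simply connected, let $g(L)$ count
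  the homotopy classes of $L$-Lipschitz maps $X \to Y$.  Gromov conjectured that
  the exponent $\lim \log_L g(L)$ is an integer determined by rational homotopy
  theory; Manin showed that it can be any rational number $r \geq 4$.  We
  determine all possible exponents: they are exactly the nonnegative limits of
  computable sequences of rational numbers.  The limit need not exist, and we
  also determine the possible pairs of lower and upper limits.  Growth
  $\Theta(L^r)$ occurs for every positive algebraic $r$, and for numbers such as
  $e$ and $\pi$.  Finally, rationally equivalent targets can have different
  exponents, which answers a question of Manin and Weinberger.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ and $Y$ be finite complexes with piecewise Riemannian metrics, and assume
that $Y$ is simply connected.  The \emph{growth function} $g_{[X,Y]}(L)$ is the
number of classes in $[X,Y]$ which contain an $L$-Lipschitz map.  Its \emph{lower
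and upper exponents}
$$\liminf_{L \to \infty} \log_L g_{[X,Y]}(L) \qquad\text{and}\qquad
\limsup_{L \to \infty} \log_L g_{[X,Y]}(L)$$
depend only on the homotopy types of $X$ and $Y$.  When they agree, we call their
common value the \emph{growth exponent} of $[X,Y]$.

The study of this function goes back to Gromov \cite{GrHED}, who later
conjectured \cite[Ch.~7]{GrMS} that it is always asymptotic to $L^\alpha$ for an
integer $\alpha$ which can be read off from rational homotopy theory.  Manin and
Weinberger \cite{IRMC} proved that the upper exponent is finite, but found an
example with growth $\Theta(L^8\log L)$.  Manin \cite{zoo} then showed that every
rational number $r \geq 4$ is a growth exponent, and Berdnikov and Manin
\cite{scal} sharpened this by proving that the growth in those examples is
$\Theta(L^r)$.  These results leave open which smaller exponents occur, whether
the exponent is always rational, and whether it always exists.

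In this paper we settle all three questions.  A sequence of rational numbers is
\emph{computable} if some algorithm lists its terms in order.

\begin{thmA} \label{A}
  A real number $r \geq 0$ is the growth exponent of $[X,Y]$ for some finite
  complexes $X$ and $Y$, with $Y$ simply connected, if and only if it is the
  limit of a computable sequence of rational numbers.

  More generally, real numbers $0 \leq r_- \leq r_+$ are the lower and upper
  exponents of such a set $[X,Y]$ if and only if they are the lower and upper
  limits of a computable sequence of rational numbers.  All of these
  possibilities occur for a single simply connected domain $X=X_0$.
\end{thmA}

No rate of convergence is required.  Thus the exponents include all nonnegative
rational numbers, all other nonnegative computable numbers, and some
noncomputable ones, such as the sum of $2^{-n}$ over those $n$ for which the
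$n$th Turing machine halts.  The growth can also oscillate between any two
rational powers of $L$.

One cannot ask for growth $\Theta(L^r)$ throughout this range, since that forces
$r$ to be computable (Theorem \ref{thm:nec}).  We do obtain it for a large class
of numbers.  The \emph{elementary numbers} are the smallest algebraically closed
subfield of $\mathbb{C}$ which is closed under exponentials and all branches of
the logarithm.  They include the algebraic numbers, $e$, $\pi$ and $\log_2 3$.

\begin{thmA} \label{B}
  For every elementary real number $r>0$ and every $s \in \Q$, there is a simply
  connected finite complex $Y$ with $g_{[X_0,Y]}(L)=\Theta(L^r(\log L)^s)$.
\end{thmA}

Manin and Weinberger asked \cite[\S1.1]{IRMC} whether growth is at least an
invariant of the rational homotopy type of $Y$, and showed that it is when $Y$
has positive weights.  In general the answer is no.

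\begin{thmA} \label{C}
  For any two growth exponents $r$ and $r'$ allowed by Theorem \ref{A}, there are
  simply connected finite complexes $Y$ and $Y'$ of the same rational homotopy
  type such that $[X_0,Y]$ has growth exponent $r$ and $[X_0,Y']$ has growth
  exponent $r'$.
\end{thmA}

\subsection*{Techniques}
It is observed in \cite{IRMC} that mapping classes resemble integer points of a
variety, and quadratic Diophantine equations were encoded in extension problems
in \cite{CKMVW}.  When no part of the map is prescribed, cup products give only
homogeneous equations.  We supply the missing constant term using a space of
Arkowitz and Lupton \cite{AL} whose only rational self-maps are zero and the
identity.  (Costoya and Viruel \cite{CV} used similar spaces to realize finite
groups as groups of self-equivalences.)  Manin's shadowing principle \cite{PCDF}
then identifies the Lipschitz constant with a power of the size of a solution.

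It remains to write down equations with a prescribed number of solutions of each
size.  The solution of Hilbert's tenth problem does not suffice for this, since
it uses auxiliary variables which are too large and take too many values.  The
second difficulty was recently overcome by OpenAI \cite{OAI}, using heights on an
elliptic curve; see also the simplified proof of Cantone and Omodeo \cite{CO}.
We adapt their argument to define a function of size $\Theta(2^N)$ using
auxiliary variables which are both few and polynomially bounded.  With it we
produce about $2^{KqN}$ mapping classes of Lipschitz constant about $2^{KN}$,
where $K$ is fixed and $q$ is the current output of a slowly running computation.

\subsection*{Outline of the paper}
Section 2 states the results we quote.  Section 3 converts counting problems into
growth functions, and Section 4 constructs the exponential function.  The
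examples for all three theorems are assembled in Section 5.  In Section 6 we show
that no other exponents occur.

\section{Technical background}

We write $\N=\{0,1,2,\ldots\}$, $|\cdot|$ for the Euclidean norm, and
$A \asymp B$ for $A=\Theta(B)$.  For nondecreasing functions, $g \approx h$ means
that for some $C$ and all large $L$,
$$C^{-1}h(L/C) \leq g(L) \leq Ch(CL).$$
This relation preserves lower and upper exponents.  Up to $\approx$, the function
$g_{[X,Y]}$ is a homotopy invariant of $X$ and $Y$, so we may take all finite
complexes to be simplicial.

\subsection{The shadowing principle}

We refer to \cite{FHT} for rational homotopy theory.  Let $\Omega^*X$ be the
algebra of piecewise smooth forms on $X$.  Fix a minimal model
$m_Y:\M_Y \to \Omega^*Y$ and a set of free generators for it.  The
\emph{dilatation} of a homomorphism $\varphi:\M_Y \to \Omega^*X$ is
$$\Dil\varphi=\max_v \lVert\varphi(v)\rVert_\infty^{1/\deg v},$$
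where $v$ ranges over the generators of degree at most $\dim X$.

\begin{thm}[{\cite[Thm.~4.1]{PCDF}}] \label{thm:shadow}
  Let $X$ and $Y$ be finite complexes with $Y$ simply connected.  If
  $\varphi:\M_Y \to \Omega^*X$ is homotopic to $f^*m_Y$ for a map $f:X \to Y$,
  then $f$ is homotopic to a $C(\Dil\varphi+1)$-Lipschitz map, where $C$ is
  independent of $f$ and $\varphi$.
\end{thm}

\subsection{A rigid space} \label{S:rigid}

Let $\A=\Lambda(u_1,u_2,v_1,v_2,v_3,w)$ be the minimal algebra over $\Q$ with
generators of degrees $18,22,75,79,83,197$ and differential
\begin{gather*}
  du_1=du_2=0,\qquad dv_1=u_1^3u_2,\qquad dv_2=u_1^2u_2^2,\qquad dv_3=u_1u_2^3,\\
  dw=v_1v_2u_2^2-v_1v_3u_1u_2+v_2v_3u_1^2+u_1^{11}+u_2^9.
\end{gather*}
By \cite[Example 5.1]{AL}, the only endomorphisms of $\A$ are zero and the
identity.  (For degree reasons, an endomorphism multiplies each generator by a
scalar.  The scalars $\lambda,\mu$ for $u_1,u_2$ determine the others and satisfy
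$\lambda^{11}=\mu^9=\lambda^5\mu^5$.)

Since $\Q[u_1,u_2]/(u_1^3u_2,u_1^{11}+u_2^9)$ is finite-dimensional, so is
$H^*(\A)$; see \cite[\S32]{FHT}.  Hence $\A$ is the minimal model of a simply
connected finite complex, which we fix and call $X_0$.  We need the following
properties.
\begin{itemize}
\item The set $[X_0,X_0]$ is finite, since rationalization of mapping classes is
  finite-to-one \cite[Thm.~10.2(i)]{Sul}.
\item The group $H^{18}(X_0;\Z)$ has rank one; let $\omega$ generate it modulo
  torsion.  Then $\omega^2$ has infinite order, and modulo torsion every self-map
  sends $\omega$ to $0$ or $\omega$.
\item We have $\A^{18}=\Q u_1$ and $\A^{35}=0$.  In particular,
  $H^{35}(X_0;\Z)$ is finite.
\end{itemize}

\subsection{Sums of squares, Pell equations and heights}

By Jacobi's formula, an integer $n \geq 1$ is a sum of six squares in
$\sum_{de=n}(16\chi(e)-4\chi(d))d^2$ ways, where $\chi$ is the nontrivial
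character modulo $4$.  The term with $e=1$ lies between $12n^2$ and $20n^2$, and
the others total less than $7n^2$ in absolute value.  Thus
\begin{equation} \label{six}
  \#\{s \in \Z^6 : |s|^2=n\} \asymp (1+n)^2 \qquad (n \geq 0).
\end{equation}
Summing over $v$, we find that uniformly in integers $1 \leq D \leq B$,
\begin{equation} \label{seven}
  \#\{(v,s) \in \Z \times \Z^6 : v^2D^2+|s|^2=B^2\} \asymp B^5/D.
\end{equation}

For $a \geq 2$ and $k \geq 0$, define integers $x_a(k)$ and $y_a(k)$ by
$$x_a(k)+y_a(k)\sqrt{a^2-1}=\bigl(a+\sqrt{a^2-1}\bigr)^k.$$
These pairs are exactly the solutions of $x^2-(a^2-1)y^2=1$ in $\N^2$, and they
satisfy
\begin{gather}
  a^k \leq x_a(k) \leq (2a)^k, \qquad y_a(k) \equiv k \pmod{a-1}, \label{P1} \\
  x_a(k)-(a-b)y_a(k) \equiv b^k \pmod{2ab-b^2-1}; \label{P2}
\end{gather}
see \cite[\S2]{Davis}.  Directly from the definition we also get
\begin{equation} \label{P3}
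  x_a(k) \geq \tfrac12(2a-1)^k, \qquad\text{and}\qquad
  x_a(jk)=x_{x_a(k)}(j) \quad\text{for }k \geq 1.
\end{equation}

Finally, fix an elliptic curve over $\Q$ whose group of rational points is
infinite cyclic, such as $y^2=x^3-2$, and a generator $P$.  If the $x$-coordinate
of a rational point $Q$ is $A/B$ in lowest terms, put $H(Q)=\max\{|A|,|B|\}$, and
put $H(0)=1$.  By the N\'eron--Tate theorem \cite[Thm.~VIII.9.3]{Sil}, there are
$c_0,\kappa>0$ such that
\begin{equation} \label{NT}
  \lvert\log H(nP)-c_0n^2\rvert \leq \kappa \qquad\text{for all } n \in \Z.
\end{equation}

\subsection{Diophantine representations}

Write $\exp_h$ for the $h$th iterate of $n \mapsto 2^n$.  We use the
Davis--Putnam--Robinson--Matiyasevich theorem in the following bounded form.

\begin{thm}[see \cite{AM,GD}] \label{thm:DPRM}
  Suppose that membership of $a$ in a set $A \subseteq \N^k$ can be decided in
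  time $\exp_{h_0}(\max_i a_i)$ for some $h_0$.  Then there are an integer
  polynomial $G$ and a number $h$ such that $a \in A$ if and only if $G(a,w)=0$
  for some $w \in \N^l$, and in that case one can choose $w$ with
  $\max_i w_i \leq \exp_h(\max_i a_i)$.
\end{thm}

In \cite{GD} this appears as the provability of the representation theorem in
$I\Delta_0+\exp$, a theory whose provably total recursive functions are bounded
by the $\exp_h$.

\section{From integer points to mapping classes}

\subsection{Quadratic systems}

A \emph{quadratic system} is a list $F=(F_1,\ldots,F_m)$ of polynomials of degree
at most $2$ in $\Z[t_1,\ldots,t_n]$.  We call it \emph{anisotropic} if their
homogeneous parts of degree $2$ have no common zero in $\Q^n \setminus \{0\}$.
We write $\hat F_j(t_0,t)=t_0^2F_j(t/t_0)$.

\begin{thm} \label{thm:quad}
  For every anisotropic quadratic system $F$ there is a simply connected finite
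  complex $Y_F$ such that
  $$g_{[X_0,Y_F]}(L) \approx 1+\#\{t \in \Z^n : F(t)=0,\ |t| \leq L^{18}\}.$$
\end{thm}
\begin{proof}
  Let $B=X_0 \times K(\Z,18)^n$.  Let $\iota_0 \in H^{18}(B;\Z)$ be the pullback
  of $\omega$, and let $\iota_1,\ldots,\iota_n$ be the fundamental classes of the
  other factors.  Define $E$ to be the homotopy fiber of the map
  $B \to K(\Z,36)^m$ given by the classes $\hat F_j(\iota_0,\ldots,\iota_n)$.
  This space is simply connected and of finite type, with minimal model
  \begin{equation} \label{ME}
    \M_E=\A \otimes \Lambda(a_1,\ldots,a_n,b_1,\ldots,b_m),\qquad
    da_i=0,\quad db_j=\hat F_j(a_0,\ldots,a_n).
  \end{equation}
  Here $\deg a_i=18$, $\deg b_j=35$, and $a_0 \in \A^{18}$ represents $\omega$.

  Put $D=\dim X_0+4$, and let $Y=Y_F \to E$ be the $D$th stage of a homology
  decomposition \cite[\S4.H]{Hat}.  That is, $Y$ is a simply connected finite
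  complex with no homology above degree $D$, and the map is an isomorphism on
  homology through degree $D$.  The map is then $D$-connected.  Hence
  $[X_0,Y]=[X_0,E]$, and $\M_Y$ agrees with $\M_E$ through degree $\dim X_0+2$.
  Generators of higher degree play no role in homomorphisms to $\Omega^*X_0$ or
  homotopies between them.

  We first prove the upper bound.  Given $f:X_0 \to Y$, define integers
  $t_0,\ldots,t_n$ by $f^*\iota_i=t_i\omega$ modulo torsion.  By
  \S\ref{S:rigid}, $t_0 \in \{0,1\}$ and $\hat F(t_0,t)=0$.  If $t_0=1$, this
  says that $F(t)=0$; if $t_0=0$, anisotropy gives $t=0$.  Each tuple $(t_0,t)$
  comes from boundedly many classes in $[X_0,B]$, since $[X_0,X_0]$ and the
  torsion of $H^{18}(X_0;\Z)$ are finite.  Each of those has at most
  $|H^{35}(X_0;\Z)|^m$ lifts to $[X_0,E]$.  Finally, if $f$ is $L$-Lipschitz,
  integrating the pullback of a form representing $\iota_i$ over a fixed
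  $18$-cycle gives $t_i=O(L^{18})$.

  For the lower bound, let $F(t)=0$.  The map
  $(\id,t_1\omega,\ldots,t_n\omega):X_0 \to B$ pulls the class
  $\hat F_j(\iota_0,\ldots,\iota_n)$ back to $F_j(t)\omega^2=0$, so up to
  homotopy it lifts to a map $f_t:X_0 \to Y$.  Different $t$ give different
  homotopy classes.  Let $\psi_t:\M_E \to \A$ be a Sullivan representative of the
  composite $X_0 \to Y \to E$.  Its restriction to $\A$ is nonzero, and is
  therefore the identity.  Since $\A^{18}=\Q a_0$ and $\A^{35}=0$, we also have
  $\psi_t(a_i)=t_ia_0$ and $\psi_t(b_j)=0$.  So $m_{X_0}\psi_t$, which is
  homotopic to $f_t^*m_Y$, has dilatation $O(1+|t|^{1/18})$.  By Theorem
  \ref{thm:shadow}, $f_t$ is homotopic to an $O(1+|t|^{1/18})$-Lipschitz map.
\end{proof}

\subsection{Tame sets}

Anisotropic systems are awkward to design directly, so we pass to a more flexible
class of counting problems.

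\begin{defn}
  A set $S \subseteq \Z^k$ is \emph{tame} if there are finitely many integer
  polynomials $G_i(z,w)$ and a constant $C$ with the following properties.  Call
  an integer vector $w$ a \emph{witness} for $z$ if $G_i(z,w) \geq 0$ for all
  $i$.  Then $z \in S$ if and only if $z$ has a witness; no $z$ has more than $C$
  witnesses; and every witness for $z$ satisfies $|w| \leq (2+|z|)^C$.  A
  function is \emph{tame} if its graph is.
\end{defn}

Products and finite intersections of tame sets are clearly tame.  So are finite
unions: given two systems $G_i(z,w) \geq 0$ and $G'_j(z,w') \geq 0$, use
$$e^2=e,\quad eG_i(z,w) \geq 0,\quad (1-e)G'_j(z,w') \geq 0,\quad
(1-e)w=0,\quad ew'=0.$$
Thus Boolean combinations of polynomial inequalities define tame sets, and adding
or removing finitely many points preserves tameness.  We may also forget some
coordinates of a tame set, provided that they take boundedly many values once the
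others are fixed, and are polynomially bounded in terms of the others.

In particular, a composition of tame functions is tame whenever the intermediate
values are polynomially bounded in terms of the input and output.  Division with
remainder and integer parts of roots are tame.  So is the condition that a
fraction $A/B$ with $B>0$ be in lowest terms, as witnessed by
$\alpha A+\beta B=1$ with $0 \leq \alpha<B$.  We use these rules without further
comment.

\begin{thm} \label{thm:tame}
  Let $S \subseteq \Z^k$ be tame, and let $U,T,W$ be three of the coordinates.
  Suppose that for some $C$, every $z \in S$ satisfies
  $$U,T \geq 2,\qquad W \geq 1,\qquad |z| \leq \min\{U,T\}^C.$$
  Then there are an integer $K \geq 1$ and an anisotropic quadratic system $F$
  such that
  $$g_{[X_0,Y_F]}(L) \approx 1+\sum_{z \in S,\ U^K \leq L} \frac{T^K}{W}.$$
\end{thm}
\begin{proof}
  Adjoin to each $z$ its witnesses, and also integers $p,q \geq 0$ with
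  $$p^2-3q^2=1,\qquad U^{18} \leq p<4U^{18}.$$
  There are one or two such pairs, since $x_2(j+1)/x_2(j) \in [2,4)$.  This
  preserves the hypotheses and changes the sum by a bounded factor.  So we may
  assume that $p$ and $q$ are coordinates and that $S$ is defined by inequalities
  $G_i(z) \geq 0$ without witnesses.  By Theorem \ref{thm:quad}, it is enough to
  find an anisotropic quadratic system whose integer solutions project to $S$,
  with $\asymp T^K/W$ solutions over each $z$, all of norm $\asymp p^K$.

  Put $\Pi=\prod_i(1+G_i(z))^2$, and fix an even $b>0$ such that $W\Pi \leq T^b$
  and $p \leq T^b$ on $S$.  For $e,f \in \N$ to be chosen, consider the following
  equations, each with its own new variables $s \in \Z^6$ and, where it occurs,
  $v \in \Z$:
  \begin{align*}
    |s|^2 &= G_i(z) && \text{for each } i,\\
    v^2(W\Pi)^2+|s|^2 &= T^{2b} && \text{once},\\
    v^2p^2+|s|^2 &= T^{2b} && e\text{ times},\\
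    |s|^2 &= T && f\text{ times}.
  \end{align*}
  They have no solutions unless $z \in S$.  For $z \in S$, by \eqref{six} and
  \eqref{seven}, the number of solutions is
  \begin{equation} \label{count}
    \asymp \Pi \cdot \frac{T^{5b}}{W\Pi} \cdot \Bigl(\frac{T^{5b}}{p}\Bigr)^e
    \cdot T^{2f}=\frac{T^{5b(e+1)+2f}}{Wp^e}.
  \end{equation}
  Make the system quadratic by introducing a variable for each nonlinear monomial
  dividing one which occurs, together with an equation expressing it as a product
  of two variables for monomials of lower degree.  This does not change the
  number of solutions.  Let $\xi \in \Z^\nu$ be the vector of all variables so
  far, including $z$.  There is an $I \geq 1$ such that every entry of every
  solution satisfies $\xi_i^2 \leq p^{2^I}$.  Moreover, $I$ can be chosen
  independently of $e$ and $f$, since increasing these only adds copies of the
  same equations.  Now set $e=2^{I+1}$, and choose $J>I$ and $f$ so that
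  $$K:=2^J=5b(e+1)+2f.$$

  Write $(p_0,q_0)=(p,q)$, and for $1 \leq j \leq J$ add variables and equations
  \begin{equation} \label{tower}
    p_j=2p_{j-1}^2-1,\qquad q_j=2p_{j-1}q_{j-1},\qquad p_j^2-3q_j^2=1.
  \end{equation}
  The first two equations determine $p_j$ and $q_j$, and the third then holds by
  induction.  We have $p^{2^j} \leq p_j \leq (2p)^{2^j}$.  Lastly, with one more
  $s \in \Z^6$, add the equation
  \begin{equation} \label{ball}
    |\xi|^2+|s|^2=2\nu p_I.
  \end{equation}
  Since $|\xi|^2 \leq \nu p_I$, this multiplies the count \eqref{count} by a
  factor $\asymp p_I^2 \asymp p^e$.  So there are $\asymp T^K/W$ solutions over
  $z$, and each has norm $\asymp p_J \asymp p^K$.

  The resulting system is anisotropic.  Indeed, at a common rational zero of the
  degree $2$ parts, \eqref{ball} gives $\xi=0$ and $s=0$, and the last equation
  in \eqref{tower} gives $p_j=q_j=0$.
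\end{proof}

\section{A tame exponential}

The aim of this section is to prove the following.

\begin{thm} \label{thm:exp}
  There is a tame function $\Ex:\N \to \N$ with $\Ex(N) \asymp 2^N$ and
  $\Ex(N) \geq 2$ for $N \geq 1$.
\end{thm}

The height comparison in the next proof is due to \cite[Prop.~4.2]{OAI}.  There,
as here, it is used to bound the index of a solution of a Pell equation, which is
then recovered by the classical congruence \eqref{P1}.  We give the full argument
because we need polynomial bounds on the witnesses.

\begin{lem} \label{lem:R}
  There is a strictly increasing tame function $R:\N \to \N$ with $R(0)=0$ such
  that, for some $c>0$ and all $n \geq 1$, we have $R(n) \geq 2^n$ and
  $\log R(n)=cn^4+O(1)$.
\end{lem}
\begin{proof}
  In the notation of \eqref{NT}, choose an integer $\Gamma>e^{5\kappa}$, and then
  an integer $m>0$ such that $c:=m^2c_0>1+\log\Gamma$.  Put $H_n=H(mnP)$.  Then
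  $\lvert\log H_n-cn^2\rvert \leq \kappa$, so $H_{n+1}>2H_n$ for $n \geq 0$.  Set
  $R(0)=0$ and $R(n)=H_{n^2}$ for $n \geq 1$.  Only tameness needs proof.

  For all $j,n \in \Z$,
  $$\Bigl\lvert\log\frac{H_{j+1}}{H_jH_n^2H_1}-2c(j-n^2)\Bigr\rvert
  \leq 5\kappa.$$
  Hence the fraction lies in $[\Gamma^{-1},\Gamma]$ if and only if $j=n^2$.  It
  follows that the set
  $$\{(H_n,H_{n^2}) : n \geq 1\}$$
  is tame.  Indeed, take as witnesses the reduced numerators and denominators of
  the coordinates of five affine rational points
  $$Q,\quad Q',\quad mQ,\quad mQ',\quad m(Q'+P)$$
  on the curve.  The relations among these points are algebraic.  Writing $Q=nP$
  and $Q'=jP$, the heights of the last three are $H_n$, $H_j$ and $H_{j+1}$, so
  we can impose $j=n^2$ by two polynomial inequalities.  A given pair
  $(H_n,H_{n^2})$ then determines $Q'$, and determines $Q$ up to sign.  All the
  witnesses have size $e^{O(n^4)}$, which is polynomial in $H_{n^2}$.

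  It remains to recover $n$ from $(a,b)=(H_n,H_{n^2})$.  The conditions
  $$x,y \geq 0,\qquad x^2-(a^2-1)y^2=1,\qquad x \leq b<ax+(a^2-1)y$$
  single out the pair $(x_a(k),y_a(k))$ for which $x_a(k) \leq b<x_a(k+1)$.  By
  \eqref{P1},
  $$k\log a \leq \log b<(k+1)\log 2a,$$
  and so $k=n^2+O(1)$.  For large $n$, therefore, $k$ is the remainder of $y$
  modulo $a-1$, and $n$ is the unique positive integer with
  $n^2-n<k \leq n^2+n$.  This describes the graph of $R$ tamely, apart from
  finitely many points.
\end{proof}

Since $R(n+1)$ is polynomially bounded in terms of $R(n)$, the inverse function
\begin{equation} \label{ell}
  \ell:\N \to \N,\qquad \ell(z)=n \iff R(n) \leq z<R(n+1),
\end{equation}
is also tame.  For a large enough integer $C_1$, the tame function
$\Lg z=C_1(\ell(z)+1)^4$ satisfies
$$\log_2 z \leq \Lg z=O(\log 2z) \qquad (z \geq 1).$$

\begin{lem} \label{lem:pow}
  \begin{enumerate}[(i)]
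  \item The function $(a,k) \mapsto (x_a(k),y_a(k))$ is tame on the domain
    $k \geq 0$, $a \geq k^2+2$.
  \item There is a positive integer function $B$ with
    $\log B(b,k)=O(k^2\log(b+k))$ such that $(b,k) \mapsto (b^k,B(b,k))$ is tame
    on the domain $b \geq 2$, $k \geq 0$.
  \end{enumerate}
\end{lem}
\begin{proof}
  For (i), consider the conditions
  $$x,y \geq 0,\quad x^2-(a^2-1)y^2=1,\quad y \equiv k \pmod{a-1},\quad
  \Lg x<a-1.$$
  Any solution is $(x_a(k'),y_a(k'))$ for some $k' \leq \log_2x<a-1$.  Since
  $k<a-1$ as well, \eqref{P1} gives $k'=k$.  Conversely,
  $\Lg x_a(k)=O(\sqrt a\log a)$, so $(x_a(k),y_a(k))$ is a solution for all but
  finitely many pairs $(a,k)$ in the domain.

  For (ii), put $B(b,0)=1$.  For $k \geq 1$, put $a=x_{b+k^2}(k)$ and
  $B(b,k)=x_a(k)$.  The bound on $B$ follows from \eqref{P1}, as do the
  inequalities $k^2+2 \leq a \leq B(b,k)$ and $a>b^k$.  So (i) applies to both
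  steps.  Since $2ab-b^2-1 \geq ab>b^k$, we obtain $b^k$ as the remainder in
  \eqref{P2}.
\end{proof}

Thus we may use $b^k$ as an intermediate value in a tame definition whenever
$B(b,k)$ is polynomially bounded in terms of the coordinates we keep.

\begin{proof}[Proof of Theorem \ref{thm:exp}]
  For $N$ below a large constant, set $\Ex(N)=2^N$.  Otherwise, let
  $k=\lfloor N^{1/3} \rfloor+1$ and write $N=d_2k^2+d_1k+d_0$ with
  $0 \leq d_i<k$.  Put $a=2^{k-1}$, so that $a \geq k^2+2$, and define
  $$\Ex(N)=x_{x_a(k)}(d_2) \cdot x_a(d_1) \cdot 2^{d_0}.$$
  By \eqref{P1} and \eqref{P3}, the first factor is $x_a(d_2k)$, and
  $\frac14 2^{kj} \leq x_a(j) \leq 2^{kj}$ for $0 \leq j \leq a$.  Hence
  $2^{N-4} \leq \Ex(N) \leq 2^N$.  Each step in the definition is covered by
  Lemma \ref{lem:pow}.  Since $k^2\log k=O(N)$, all the intermediate values,
  including $B(2,k-1)$ and $B(2,d_0)$, are $2^{O(N)}$.  So they are polynomially
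  bounded in terms of the output, and $\Ex$ is tame.
\end{proof}

\section{The census}

We now apply Theorem \ref{thm:tame} with $U=\Ex(N)$ and $T=\Ex(M)$.  The constant
$K$ cancels, and the exponent is governed by the ratio $M/N$.  We start with the
simplest case.

\begin{ex}
  For every real algebraic $r>0$, for instance $r=1/2$ or $r=\sqrt2$, there is a
  simply connected finite complex $Y$ with $g_{[X_0,Y]}(L)=\Theta(L^r)$.
\end{ex}
\begin{proof}
  The condition $M=\lceil rN \rceil$ is a Boolean combination of integer
  polynomial inequalities.  So the conditions
  $$N \geq 1,\quad M=\lceil rN \rceil,\quad U=\Ex(N),\quad T=\Ex(M),\quad W=1$$
  define a tame set to which Theorem \ref{thm:tame} applies.  We get
  \[g_{[X_0,Y]}(L) \approx 1+\sum_{N \geq 1,\ 2^{KN} \leq L} 2^{KrN} \asymp L^r.
  \qedhere\]
\end{proof}

For the general case, we let $M/N$ run slowly through a sequence.

\begin{thm} \label{thm:suff}
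  Let $0 \leq r_- \leq r_+<\infty$ be the lower and upper limits of a computable
  sequence of rational numbers.  Then there is an anisotropic quadratic system
  $F$ such that $[X_0,Y_F]$ has lower exponent $r_-$ and upper exponent $r_+$.
\end{thm}
\begin{proof}
  If $r_+=0$, take the single equation $t^2=0$.  Otherwise, fix a rational
  $\delta$ with $0<\delta<r_+$, and with $\delta<r_-$ if $r_->0$.

  We may assume that the terms of the sequence are nonnegative.  Take a Turing
  machine which lists them, and let $q_j$ be the last term it has finished
  writing after $j$ steps, or $0$ if there is none.  The sequence $(q_j)$ is
  bounded and has the same lower and upper limits.  The relation ``$q_j=u/v$ in
  lowest terms'' is decidable in time polynomial in $j+u+v$, and implies that
  $u,v \leq 2^{O(j)}$.  By Theorem \ref{thm:DPRM}, this relation is equivalent to
  the solvability of an equation $G(j,u,v,w)=0$ in $w \in \N^l$.  Moreover, for
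  some fixed $h \geq 1$ and every $j$, there is a solution in which $u$, $v$ and
  all the $w_i$ are at most $\exp_h(j)$.

  Let $N_j$ be the result of applying $R$ to $j$ a total of $h$ times, and let
  $j(N)$ be the result of applying $\ell$ to $N$ the same number of times.  The
  function $j(N)$ is tame.  By Lemma \ref{lem:R} and \eqref{ell}, for $j \geq 1$,
  $$j(N)=j \iff N_j \leq N<N_{j+1},\qquad N_j \geq \exp_h(j),\qquad
  N_{j+1}/N_j \to \infty.$$
  Let $S$ be the tame set of tuples $(N,j,u,v,w,M,U,T,W)$ satisfying
  \begin{gather*}
    j=j(N) \geq 1,\qquad G(j,u,v,w)=0,\qquad 0 \leq u,v,w_i \leq N,\qquad
    u \geq \delta v,\\
    M=\lceil uN/v \rceil,\qquad U=\Ex(N),\qquad T=\Ex(M),\qquad W=1.
  \end{gather*}
  On $S$ we have $M=\lceil q_{j(N)}N \rceil \asymp N$, so Theorem \ref{thm:tame}
  applies.  A given $N \geq N_1$ occurs in $S$ if and only if
  $q_{j(N)} \geq \delta$, and then it occurs at most $(N+1)^l$ times.  Put
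  $$\mu(n)=\max\{q_{j(N)}N : N_1 \leq N \leq n,\ q_{j(N)} \geq \delta\},$$
  with $\max\emptyset=0$.  Then
  $$\log_2\Bigl(1+\sum_{z \in S,\ N \leq n} T^K\Bigr)=K\mu(n)+O(\log n).$$
  Since $U^K \asymp 2^{KN}$, the lower and upper exponents of $[X_0,Y_F]$ are the
  lower and upper limits of $\mu(n)/n$.

  As $j(N) \to \infty$, the upper limit is at most $r_+$.  It equals $r_+$, since
  $\mu(N_j) \geq q_jN_j$ whenever $q_j \geq \delta$, and $\delta<r_+$.  For
  $n=N_{j+1}-1$ we have
  $$\frac{\mu(n)}{n} \leq \max\Bigl\{q_j,\ \frac{N_j}{n}\sup_i q_i\Bigr\}
  \leq q_j+o(1),$$
  so the lower limit is at most $r_-$.  This finishes the proof if $r_-=0$.  If
  $r_->0$, then $q_j \geq \delta$ for all large $j$.  In that case
  $\mu(n)/n \geq q_{j(n)}$ for all large $n$, so the lower limit is $r_-$.
\end{proof}

To control the growth up to a constant, we need $M=rN+O(1)$ with boundedly many
witnesses.  Identify $\Z[i]$ with $\Z^2$.  Call $\zeta \in \mathbb{C}$
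\emph{approximable} if for every $j \geq 1$ there is a tame set of triples
$(N,\Ex(N),z)$, with $N \geq 1$ and $z \in \Z[i]$, in which every sufficiently
large $N$ occurs and on which
$$z/N^j=\zeta+O(N^{-j}).$$
Each $N$ then occurs boundedly many times.  So in showing that a number is
approximable, we may use approximations to other numbers as witnesses, along with
any tame computation whose intermediate values are $2^{O(N)}$.

\begin{lem} \label{lem:elem}
  Every elementary number is approximable.
\end{lem}
\begin{proof}
  Fix $j$, and consider only large $N$.  The approximable numbers form a field:
  perform the field operations on the approximations and round the result to
  $N^{-j}\Z[i]$.

  Next we approximate the exponential.  Put $n=\lfloor N^{1/4} \rfloor$ and
  $$e_N(w)=\Bigl(\sum_{k=0}^{4j} \frac{(w/n)^k}{k!}\Bigr)^n.$$
  Uniformly for $w$ in a bounded set, the inner sum is $e^{w/n}+O(n^{-4j-1})$,
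  and so $e_N(w)=e^w+O(N^{-j})$.  For such $w=z/N^j$ we have
  $e_N(w)=\beta^n/b^n$, where $b=(4j)!\,(nN^j)^{4j}$ and
  $\beta=\beta_1+\beta_2i$ is an integer polynomial in $z$, $n$ and $N$.  Put
  $Q=4(2+|\beta|^2)^n$.  The real and imaginary parts of $\beta^n$ are the unique
  integers $u,v$ with $|u|,|v| \leq Q/4$ and
  $$u+vQ \equiv (\beta_1+\beta_2Q+Q^2+1)^n \pmod{Q^2+1}.$$
  Thus $e_N(w)$ can be computed exactly by three applications of Lemma
  \ref{lem:pow}(ii).  The logarithms of all the intermediate values are
  $O(n^3\log N)=O(N)$.  It follows that $e^\zeta$ is approximable whenever
  $\zeta$ is.

  Finally, let $\zeta$ be a simple zero of a function $\Phi$ which is either a
  polynomial with approximable coefficients or of the form $e^w-\eta$ with $\eta$
  approximable.  Choose a disk $\Delta$ with center in $\Q(i)$ and rational
  radius, containing $\zeta$ in its interior, on which
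  $|\Phi(w)| \asymp |w-\zeta|$.  Replacing the constants in $\Phi$ by their
  approximations and $e^w$ by $e_N(w)$ gives a function
  $\Phi_N=\Phi+O(N^{-j})$ on $\Delta$.  For a large integer $C$, the conditions
  $$z/N^j \in \Delta,\qquad |\Phi_N(z/N^j)| \leq CN^{-j}$$
  hold for a Gaussian integer $z$ nearest to $N^j\zeta$, and imply
  $z/N^j=\zeta+O(N^{-j})$.  So $\zeta$ is approximable.  Hence the field of
  approximable numbers is algebraically closed and closed under logarithms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
  Write $s=s_1-s_2$ with $s_1 \in \N$ and $s_2 \geq 0$.  Take the triples
  $(N,U,z)$ given by Lemma \ref{lem:elem} for $\zeta=r$ and $j=1$, with $N$
  sufficiently large, and adjoin coordinates $M,T,W,w$ subject to
  $$M=\operatorname{Re}z,\qquad T=\Ex(M),\qquad W=\lceil N^{s_2} \rceil,\qquad
  1 \leq w \leq N^{s_1}.$$
  This defines a tame set with $\asymp N^{s_1}$ points over each large $N$, all
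  with $M=rN+O(1)$.  By Theorem \ref{thm:tame},
  \[g_{[X_0,Y_F]}(L) \approx 1+\sum_{N \geq 1,\ 2^{KN} \leq L} N^s2^{KrN}
  \asymp L^r(\log L)^s. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
  By Theorem \ref{thm:suff}, the exponents $r$ and $r'$ are realized by
  anisotropic quadratic systems $F(t)$ and $F'(t')$.  The system
  $$\hat F(\sigma,t)=0,\qquad \hat F'(\sigma',t')=0,\qquad \sigma^2=\sigma,\qquad
  (\sigma')^2=\sigma'$$
  is also anisotropic.  Let $G$ be obtained from it by substituting $2\sigma'$
  for $\sigma'$, and $G'$ by substituting $2\sigma$ for $\sigma$.  An integer
  solution of $G$ has $\sigma'=0$, and hence $t'=0$.  So the solutions of $G$ are
  the origin and the points $(\sigma,t,\sigma',t')=(1,t,0,0)$ with $F(t)=0$.  By
  Theorem \ref{thm:quad}, $[X_0,Y_G]$ has growth exponent $r$.  Likewise,
  $[X_0,Y_{G'}]$ has growth exponent $r'$.

  On the other hand, $G$ and $G'$ differ by a rational linear change of
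  variables, so the corresponding algebras \eqref{ME} are isomorphic.  It remains
  to note that the rational homotopy type of $E$ determines that of the homology
  section $Y$.  Indeed, the generators of a minimal Quillen model are the
  desuspended reduced rational homology \cite[\S24]{FHT}.  So the map $Y \to E$
  identifies the minimal Quillen model of $Y$ with the subalgebra of that of $E$
  generated in degrees less than $D$.
\end{proof}

\section{Computability}

We finish by proving the converse of Theorem \ref{thm:suff}.  Together the two
results give Theorem \ref{A}.

\begin{thm} \label{thm:nec}
  Let $X$ and $Y$ be finite complexes with $Y$ simply connected.  Then the lower
  and upper exponents of $[X,Y]$ are the lower and upper limits of a computable
  sequence of rational numbers.  If $g_{[X,Y]}(L)=\Theta(L^r)$, then $r$ is a
  computable real number.
\end{thm}
\begin{proof}
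  Let $\sd_kX$ be the edgewise subdivision \cite{EG} of $X$ in which each edge is
  cut into $2^k$ pieces.  Its simplices are uniformly bilipschitz to regular
  simplices of side $2^{-k}$.  Let $\gamma(k)$ be the number of homotopy classes
  which contain a simplicial map $\sd_kX \to Y$.  Every such map is
  $C2^k$-Lipschitz for a fixed $C$.  Conversely, for a small fixed $c>0$, a
  $c2^k$-Lipschitz map takes the star of each vertex of $\sd_kX$ into the open
  star of a vertex of $Y$, and so has a simplicial approximation.  Therefore
  $$g_{[X,Y]}(c2^k) \leq \gamma(k) \leq g_{[X,Y]}(C2^k).$$

  Filakovsk\'y and Vok\v{r}\'inek \cite[Thm.~A]{FV} give an algorithm which
  decides whether two simplicial maps between finite simplicial sets, with simply
  connected target, are homotopic as pointed maps.  After collapsing a maximal
  tree in $Y$ all our maps are pointed, and pointed and free homotopy agree
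  because $Y$ is simply connected.  Hence $\gamma$ is computable, and the
  sequence
  $$q_k=\frac{\lfloor \log_2\gamma(k) \rfloor}{k}$$
  has the required lower and upper limits.  If $g_{[X,Y]}(L)=\Theta(L^r)$, then
  $|q_k-r| \leq C'/k$ for some integer $C'$, so $r$ can be computed to any
  prescribed accuracy.
\end{proof}

Thus the set of $r>0$ for which the growth can be exactly $\Theta(L^r)$ contains
the positive elementary numbers and is contained in the computable ones.  Unlike
the set of growth exponents, we have not determined it precisely.

\end{document}
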